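\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pet}{Pet}

\title{Knotting of random polygons in confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Frisch--Wasserman--Delbr\"uck conjecture for random polygons confined to a fixed bounded region. For uniform random polygons, and for confined Gaussian and equilateral polygons with $n$ edges, every knot type has probability at most $\exp(-n^{2/3}/(\log n)^{14})$. The same bound holds in the Petaluma and grid models, where the earlier bounds were polynomial. We also confirm a conjecture of Even-Zohar, Hass, Linial, and Nowik: in the Petaluma model, every finite type invariant of order $D$ has a limiting distribution at scale $n^D$.

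The proofs adapt the switching method and the Gaussian kernel limit which Sah and Sawhney used for intransitive dice. Switches turn finite type invariants into polynomials in fair coins, with leading terms given by linking numbers, and a dimension count bounds the point probabilities of many such polynomials at once.
\end{abstract}
\maketitle

\section{Introduction}
We study the following models of random knots. All knots are oriented.

\begin{definition}\label{def:polygon}
Let $\Omega\subseteq\mb{R}^3$ be bounded, open, and nonempty, and let $\mu$ be a rotation invariant probability measure on $\mb{R}^3\setminus\{0\}$. Let $\Lambda_k$ be the measure on paths $(x_0,\ldots,x_k)$ obtained by taking $x_0$ from Lebesgue measure, taking independent steps of law $\mu$, and restricting to $\Omega^{k+1}$. Call $(\Omega,\mu)$ \emph{admissible} if, for some $q\ge1$, the pair $(x_0,x_q)$ has a density $p_q$ under $\Lambda_q$ which is bounded above and below by positive constants on $\Omega^2$. The \emph{confined polygon} with $n$ edges is $\Lambda_n$ conditioned on $x_n=x_0$.
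\end{definition}

The conditioning is made precise in Section~\ref{sec:switch}. There are three standard examples.
\begin{itemize}
\item The \emph{uniform random polygon}, or random jump model, joins $n$ independent uniform points of $\Omega$ in cyclic order. Here $\mu$ is uniform on a ball of radius $\operatorname{diam}\Omega$.
\item In the \emph{confined Gaussian polygon}, $\mu$ is a standard Gaussian.
\item In the \emph{confined equilateral polygon}, $\mu$ is uniform on the unit sphere and $\Omega$ is a ball of fixed radius $R>1$.
\end{itemize}
We also treat two combinatorial models.

\begin{definition}\label{def:petal}
For odd $n$ and distinct reals $z_1,\ldots,z_n$, let $\Pet(z_1,\ldots,z_n)$ be the knot whose $i$th arc is
\[(\cos n\theta\cos\theta,\ \cos n\theta\sin\theta,\ z_i|\sin n\theta|),\qquad (i-1)\pi/n\le\theta\le i\pi/n.\]
It projects to a rose with $n$ petals, and its $i$th arc meets the vertical axis at height $z_i$. The \emph{Petaluma model} takes the $z_i$ independent and uniform in $[0,1]$.

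The \emph{grid model} is the closed polygon through $(s_1,0,1),(0,t_1,0),\ldots,(s_n,0,1),(0,t_n,0)$, with all $s_i,t_i$ independent and uniform in $[0,1]$. This is the knot of a uniformly random one-component $n\times n$ grid diagram, with columns at the $s_i$ and rows at the $t_i$.
\end{definition}

Frisch and Wasserman \cite{FW61} and Delbr\"uck \cite{Del62} conjectured that a long random closed curve is knotted with probability tending to $1$. This was proved for lattice polygons by Sumners and Whittington \cite{SW88} and by Pippenger \cite{Pip89}. It was proved for unconfined Gaussian polygons by Diao, Pippenger, and Sumners \cite{DPS94}, and for unconfined equilateral polygons by Diao \cite{Dia95}. These proofs find a short knotted arc in a ball which the rest of the curve avoids. In a fixed container a typical ball of fixed size is crossed by order $n$ edges, so that argument is not available.

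The confined case is of particular interest because DNA packed in a viral capsid is heavily knotted \cite{AVTSR02}. Uniform random polygons were introduced by Millett \cite{Mil00}. Their knotting was studied numerically by Arsuaga, Blackstone, Diao, Hinson, Karadayi, and Saito \cite{ABDHKS07}, and that of confined equilateral polygons by Diao, Ernst, Montemayor, Rawdon, and Ziegler \cite{DEMRZ14}; see also the survey of Even-Zohar \cite{EZ17}. As far as we know, it had not been proved for any of the three examples that the knotting probability tends to $1$.

The closest earlier work is that of Even-Zohar, Hass, Linial, and Nowik \cite{EHLN16,EHLN18}, who introduced the Petaluma model as a tractable model without local knots. By swapping adjacent heights and applying a Littlewood--Offord inequality to the Casson invariant, they showed that each knot type has probability $O(n^{-1/10})$ in that model. Witte \cite{Wit19} adapted their argument to grid diagrams.

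Our main result covers all of these models.

\begin{theorem}\label{thm:main}
Let $K_n$ be the confined polygon for a fixed admissible pair $(\Omega,\mu)$, or a knot from the Petaluma or grid model. If $n$ is sufficiently large, then every knot type $K$ satisfies
\[\mb{P}[K_n=K]\le\exp\bigg(-\frac{n^{2/3}}{(\log n)^{14}}\bigg).\]
\end{theorem}

\begin{remark}
Taking $K$ to be the unknot gives the conjecture in confinement. The true decay is expected to be at least exponential, and we do not prove this.
\end{remark}

Since the bound is uniform in $K$, it also shows that the knot is typically complicated.

\begin{corollary}\label{cor:crossing}
In each of these models, $K_n$ has crossing number at least $n^{2/3}/(\log n)^{15}$ with probability $1-o(1)$.
\end{corollary}

The proof of Theorem~\ref{thm:main} works with the following invariants.

\begin{definition}\label{def:finite-type}
Extend a knot invariant $v$ to curves with finitely many transverse double points by the rule $v(S)=v(S_+)-v(S_-)$, where $S_\pm$ are the two resolutions of one double point. We say $v$ has \emph{order at most $D$} if it vanishes whenever there are more than $D$ double points. Its value on a curve with exactly $D$ double points then depends only on the \emph{chord diagram} which pairs their preimages on the circle. This function of chord diagrams is the \emph{symbol} of $v$.
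\end{definition}

Even-Zohar, Hass, Linial, and Nowik studied the moments of the invariants of orders $2$ and $3$ in the Petaluma model. They conjectured that every invariant of order $D$, divided by $n^D$, converges in distribution (see \cite{EHLN16,EZ17}). Our second result proves this and shows that $n^D$ is always the correct scale.

\begin{theorem}\label{thm:limit}
Let $v$ be a real invariant of order at most $D\ge1$, and let $K_{2n+1}$ be drawn from the Petaluma model. Then $v(K_{2n+1})/n^D$ converges in distribution to a random variable $H_v$, which is a sum of multiple Wiener integrals of orders $0,2,\ldots,2D$. The convergence holds jointly for any finite set of invariants. If $v$ has order exactly $D$, then $H_v$ has a density.
\end{theorem}

\subsection{First steps, method, and organization}
Our approach is modelled on the work of Sah and Sawhney \cite{SS23} on intransitive dice. They pass to independent variables and write the margin between two dice as a bilinear form built from the kernel $\sgn(x-y)$, which yields a Gaussian chaos in the limit. To control point probabilities they extract fair coins from local switches, each chosen to affect one statistic and leave the others fixed.

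For knots the kernel is the linking number; in the Petaluma model it is a mixed difference of $\sgn(x-y)$. We choose switches so that each takes part in exactly one nonzero linking number. The resulting polynomials have growing degree, so we replace the Fourier estimates of \cite{SS23} by an algebraic argument.

Section~\ref{sec:switch} constructs the switches and computes their effect on finite type invariants. Section~\ref{sec:outline} outlines the remaining steps, and Section~\ref{sec:prelim} lists the results which we quote. The point probability bound is proved in Section~\ref{sec:point}. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:crossing}, using a lemma proved in Section~\ref{sec:pattern}. Section~\ref{sec:limit} proves Theorem~\ref{thm:limit}.

\subsection*{Notation}
We write $[n]=\{1,\ldots,n\}$, and $\lk$ is the linking number. Logarithms are natural. Implied constants, and positive constants denoted $c$, may depend on the model and, in Section~\ref{sec:limit}, on $v$. Two intervals \emph{interleave} if each contains exactly one endpoint of the other.

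\section{Switching description of the models}\label{sec:switch}
We first make Definition~\ref{def:polygon} precise. For $k\ge q$, disintegrate $\Lambda_k=\int\Lambda_k^{x,y}\,dx\,dy$ according to the two endpoints, and let $p_k(x,y)$ be the mass of $\Lambda_k^{x,y}$. Cut the $n$-cycle into two or more arcs, of lengths $k_i\ge q$. The law of the polygon is proportional to $\prod_i\Lambda_{k_i}^{y_i,y_{i+1}}\,dy_i$, with the cut points $y_i$ indexed cyclically. By the Markov property, for large $n$ this does not depend on the cuts.

Any two edges lie in an arc whose law is absolutely continuous with respect to $\Lambda_{n-q}$. Steps have uniformly random directions, so the polygon is almost surely embedded.

\begin{lemma}
The three examples following Definition~\ref{def:polygon} are admissible.
\end{lemma}
\begin{proof}
For the first two take $q=1$. In the equilateral case, the sum of two free steps has density $1/(8\pi|x|)$ on $|x|<2$. Hence the sum of three or more steps has bounded density, which gives the upper bound.

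Center $\Omega$ at $0$, let $\eps=\min(R-1,1)/4$, and let $U$ be the ball of radius $\eps$ about $0$. With probability at least $c$, the step from $x$ is within $\eps$ of $-x/|x|$. It then ends at a point of norm at most $||x|-1|+\eps<R$. After $\lceil2R\rceil$ such steps the norm is at most $1+\eps$. The unit sphere about any $y\in U$ lies in $\Omega$, so two further steps reach $y$ with density at least $1/(16\pi)$. Thus $p_j\ge c$ on $\Omega\times U$ for $j=\lceil2R\rceil+2$. Since $p_j$ is symmetric, $p_{2j}\ge c^2\operatorname{vol}(U)$ on $\Omega^2$.
\end{proof}

The next definition records a knot together with a set of available switches.

\begin{definition}\label{def:necklace}
A \emph{necklace} $\Gamma$ is a tame embedding in $\mb{R}^3$ of an oriented circle in which finitely many disjoint arcs have been doubled. The $i$th doubled arc has two versions $\alpha_i^0,\alpha_i^1$ with common endpoints. The \emph{ring} $\gamma_i$ is $\alpha_i^1$ followed by the reverse of $\alpha_i^0$. For a $0$--$1$ vector $x$, the knot $\Gamma(x)$ uses the arcs $\alpha_i^{x_i}$.

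A random knot is \emph{$(m,\kappa,\delta)$-switchable} if it can be written as $\Gamma(x)$, where the rings of $\Gamma$ are indexed in cyclic order by a random subset of $[m]$, and the following hold for some $\sigma$-field $\mc{F}$. For the other $i\in[m]$ we set $\gamma_i=\emptyset$, with all linking numbers $0$.
\begin{itemize}
\item[\textbf{S1}] Given $\mc{F}$ and $\Gamma$, the bits $x_i$ are independent and fair.
\item[\textbf{S2}] Given $\mc{F}$, the rings $\gamma_1,\ldots,\gamma_m$ are independent.
\item[\textbf{S3}] For $i\ne j$, almost surely
\[\mb{P}[\lk(\gamma_i,\gamma_j)\ne0\mid\mc{F}]\ge\delta/\kappa,\qquad\mb{P}[\lk(\gamma_i,\gamma_j)\ne0\mid\mc{F},\gamma_j]\le\kappa\delta.\]
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:switchable}
For each model in Theorem~\ref{thm:main} there is $\kappa\ge1$ such that, for all large $n$ and all $0<\delta\le1/\kappa$, the knot $K_n$ is $(m,\kappa,\delta)$-switchable for some $m\ge n/\kappa$.
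\end{lemma}
\begin{proof}
Let $\sigma_1,\sigma_2,\ldots$ be independent uniform signs.

\emph{Petaluma model.} Let $\mc{F}$ be trivial and $m=\lfloor n/2\rfloor$. If $z_{2i}+\sigma_i\delta\in[0,1]$, double arc $2i$ using this second height. Call the two heights $z_{2i}^0<z_{2i}^1$. Exchanging the actual and second heights while negating $\sigma_i$ preserves the law and the necklace, and flips $x_i$. This gives \textbf{S1}, and \textbf{S2} is clear.

The ring $\gamma_i$ bounds a vertical disc, which another ring can cross only on the axis. Counting these crossings gives
\begin{equation}\label{eq:kernel}
\lk(\gamma_i,\gamma_j)=\pm\frac12\sum_{e,f\in\{0,1\}}(-1)^{e+f}\sgn(z_{2i}^e-z_{2j}^f).
\end{equation}
This is nonzero exactly when the two height intervals interleave. That event has probability at most $2\delta$ given $\gamma_j$, and probability $2\delta-3\delta^2$ overall.

\emph{Grid model.} Switch $s_{2i}$ in the same way. As a grid diagram, $\gamma_i$ is the rectangle with columns $s_{2i}^0,s_{2i}^1$ and rows $t_{2i-1},t_{2i}$. Two rectangles have nonzero linking number exactly when both their column intervals and their row intervals interleave. The rows interleave independently with probability $1/3$, so \textbf{S3} follows as before.

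\emph{Confined polygons.} Take $m=\lfloor n/(2q+2)\rfloor-1$ consecutive blocks of $2q+2$ edges, and let $\mc{F}$ be generated by their endpoints. The \emph{hinge} $H_i=(X_i^-,X_i,X_i^+)$ consists of the two middle edges of block $i$. Given $\mc{F}$, the blocks are independent. If block $i$ has endpoints $y,y'$, then $H_i$ has density
\[p_q(y,X_i^-)\,p_q(X_i^+,y')/p_{2q+2}(y,y')\]
with respect to $\Lambda_2$. This is bounded above and below by positive constants.

Let $T_\theta H$ be the hinge obtained by turning the middle vertex of $H$ through angle $\theta$ about the directed line from its first vertex to its last. If $T_{\sigma_i\delta}H_i\in\Omega^3$, double the hinge using this second position. Label the two versions so that $\alpha_i^1=T_\delta\alpha_i^0$. This gives \textbf{S2}.

Given the sum of two free steps, their law is invariant under rotations about that sum. Hence the involution $(H_i,\sigma_i)\mapsto(T_{\sigma_i\delta}H_i,-\sigma_i)$, applied when hinge $i$ is doubled, preserves the joint law of the polygon and the signs. It fixes $\mc{F}$ and $\Gamma$ and flips $x_i$, which gives \textbf{S1}. It also shows that all choices of versions give embedded polygons almost surely, so $\Gamma$ is embedded.

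For the upper bound in \textbf{S3}, note that $\gamma_i$ bounds a union of two triangles lying within $O(\delta)$ of $H_i$. If $\lk(\gamma_i,\gamma_j)\ne0$, then an edge of $H_i$ passes within $O(\delta)$ of one of the four edges of $\gamma_j$. Given $\gamma_j$ and the steps of $H_i$, this confines $X_i^-$ to eight slabs of width $O(\delta)$. These meet $\Omega$ in volume $O(\delta)$.

For the lower bound, fix a noncollinear hinge $H_*\in\Omega^3$ with steps in the support of $\mu$. Let $o$ be the midpoint of its first edge, and let $H_*'$ be its image under a rotation fixing $o$. Let $N,N'$ be normals to the planes of these hinges, and let $\nu$ be the cross product of their first edges. For almost every rotation, $\nu\cdot N$ and $\nu\cdot N'$ are nonzero and the other three pairs of edges lie on skew lines. Fix such a rotation, small enough that $H_*'\in\Omega^3$. Choose $\eps>0$ so that, for $|t|\le\eps$, translating $H_*'$ by $t\nu$ keeps it in $\Omega^3$ and keeps those three pairs disjoint.

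Let $H,H'$ lie in sufficiently small fixed neighborhoods of $H_*,H_*'$, and let $\delta$ be small. Let $\gamma,\gamma'$ be the rings formed by $H,T_\delta H$ and by $H',T_\delta H'$. As $t$ runs through $[-\eps,\eps]$, the rings $\gamma$ and $\gamma'+t\nu$ meet only at four times $t_{ef}\in(-\eps/2,\eps/2)$, where $e,f\in\{0,1\}$. At time $t_{ef}$ the first edges of $T_{e\delta}H$ and $T_{f\delta}H'+t\nu$ cross, which changes the linking number by $\pm1$.

Turning $H_*$ moves $o$ with nonzero velocity parallel to $N$, and similarly for $H_*'$ and $N'$. The crossing time is a smooth function of the hinges and angles, so
\[t_{ef}=t_{00}+e\beta\delta+f\beta'\delta+O(\delta^2),\qquad|\beta|,|\beta'|\ge c.\]
The two smallest times are therefore at least $c\delta/2$ apart. The linking number is nonzero either throughout the interval between them or throughout the interval before the first. Since $\Lambda_2$ is Lebesgue measure in the starting point, Fubini's theorem shows that the pairs of hinges with linked rings have $\Lambda_2\otimes\Lambda_2$ measure at least a constant times $\delta$. Restricting to $\sigma_i=\sigma_j=1$ finishes the proof.
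\end{proof}

Switches are useful because finite type invariants become polynomials in the bits. The next lemma is a form of a theorem of Goussarov \cite{Gou98}; see also Bar-Natan \cite{BN02}. We include a proof since we need the leading coefficients.

\begin{lemma}\label{lem:polynomial}
Let $v$ have order at most $D\ge1$ and symbol $w$, and let $\Gamma$ be a necklace. The multilinear polynomial representing $x\mapsto v(\Gamma(x))$ has degree at most $2D$. If $|U|=2D$, then the coefficient of $\prod_{i\in U}x_i$ is
\begin{equation}\label{eq:leading}
\sum_Mw(M)\prod_{\{i,j\}\in M}\lk(\gamma_i,\gamma_j).
\end{equation}
Here $M$ ranges over the perfect matchings of $U$, viewed as chord diagrams.
\end{lemma}
\begin{proof}
Fix $U$ with $|U|\ge2D$, and delete $\alpha_i^1$ for $i\notin U$. The coefficient in question is
\[\Phi(\Gamma)=\sum_{x\in\{0,1\}^U}(-1)^{|U|-\sum_ix_i}v(\Gamma(x)).\]
Let $\Psi(\Gamma)$ be \eqref{eq:leading} if $|U|=2D$, and $0$ otherwise. Extend $\Phi$ and $\Psi$ to necklaces with double points in the interiors of edges, as in Definition~\ref{def:finite-type}. A vector $x$ then contributes to $\Phi$ only if $\Gamma(x)$ contains both branches of every double point.

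We prove $\Phi=\Psi$ by downward induction on the number $h$ of double points. Both vanish for $h>D$; for $\Psi$, this is because each linking number is an affine function of the choices of resolution. Now let $h\le D$. By induction, $\Phi-\Psi$ is unchanged by crossing changes.

Suppose that some ring $\gamma_i$ carries no double point. Using crossing changes, move $\alpha_i^1$ alongside $\alpha_i^0$, so that $\gamma_i$ bounds a disc whose interior misses the necklace. The terms of $\Phi$ with $x_i=0$ and $x_i=1$ now cancel. All linking numbers of $\gamma_i$ vanish in every resolution, so $\Psi=0$ as well.

Otherwise $h=D$, $|U|=2D$, and each ring carries exactly one branch, say on $\alpha_i^{e_i}$. The double points define a matching $M$. Only $x=e$ contributes to $\Phi$, so $\Phi=(-1)^{\sum_ie_i}w(M)$. The double point joining rings $i$ and $j$ changes $\lk(\gamma_i,\gamma_j)$ by $(-1)^{e_i+e_j}$ and changes no other linking number. Hence $\Psi$ has the same value.
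\end{proof}

\section{Outline of the remaining argument}\label{sec:outline}

\subsection{Theorem~\ref{thm:main}}
Ignore logarithmic factors for this discussion. We cut the knot into $r$ arcs and select a few linked pairs of rings in each, forming a prescribed chord diagram. By \textbf{S3}, we can avoid all other linking among the selected rings if $\delta\approx1/r$. An arc with $L$ rings contains linked pairs once $L^2\delta\gg1$, so we need $L\approx\sqrt r$. The constraint $rL\le n$ allows $r\approx n^{2/3}$.

There are more than $n$ independent invariants of order about $(\log n)^2$ whose symbols vanish on products of diagrams. By Lemma~\ref{lem:polynomial}, the leading term of each is a sum of separate contributions from the $r$ arcs. We choose the diagrams so that these contributions are linearly independent. We have no control over the lower order terms, which depend on the rest of the polygon. Lemma~\ref{lem:algebra} gains a constant factor from each arc regardless of those terms.

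\subsection{Theorem~\ref{thm:limit}}
Group the heights into consecutive pairs. Lemma~\ref{lem:polynomial} writes $v$ as a sum of $U$-statistics of order at most $2D$ in these pairs. A pair followed by its reversal cancels, and so averaging over a pair uses up two units of degree. This bounds every component by $O(n^D)$ in $L^2$, and the components of that size converge to Wiener integrals.

\section{Preliminaries}\label{sec:prelim}
We give chord diagrams a base point, so that they are matchings of points on a line. Their \emph{product} is concatenation. The first result combines the theorem of Kontsevich \cite{Kon93}, that every weight system is a symbol, with the lower bound of Dasbach \cite{Das00} on the dimension of the primitive space. Both are presented in \cite{CDM12}.

\begin{theorem}\label{thm:dasbach}
For all sufficiently large $D$, the symbols of invariants of order at most $D$ which vanish on all products of two nonempty chord diagrams form a space of dimension at least $e^{\sqrt D}$.
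\end{theorem}

We use B\'ezout's theorem in the following standard form.

\begin{theorem}\label{thm:bezout}
Let $G_1,\ldots,G_N\in\mb{C}[y_1,\ldots,y_N]$ be homogeneous of positive degree, with no common zero other than $0$. Then $\mb{C}[y]/(G_1,\ldots,G_N)$ has dimension $\prod_i\deg G_i$ as a vector space.
\end{theorem}

The next statement holds because inclusion matrices have full rank \cite{Got66}.

\begin{theorem}\label{thm:up}
On the complex vector space with basis the subsets of $[j]$, the linear map $A\mapsto\sum_{i\notin A}(A\cup\{i\})$ has cokernel of dimension $\binom{j}{\lfloor j/2\rfloor}$.
\end{theorem}

Finally, we need a theorem of Shigekawa \cite{Shi80}.

\begin{theorem}\label{thm:density}
A nonconstant finite sum of multiple Wiener integrals has a density.
\end{theorem}

\section{Point probability bounds}\label{sec:point}
We first prove a Littlewood--Offord inequality for systems of polynomials; see \cite{MNV16} for the case of a single polynomial. Bounding a zero set through the leading forms of its equations is a standard use of Hilbert functions (see e.g.\ \cite{NW15}). The use of raising operators to prove Sperner-type bounds goes back to Stanley \cite{Sta80}.

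Fix $r,D,b\ge1$ and take variables $x_{lai},x_{lai}'$ for $l\in[r]$, $a\in[D]$, $i\in[b]$. Let $B$ be the complex polynomial ring in these variables modulo their squares. Given nonzero numbers $\lambda_{lai}$, define
\[\ell_{la}=\sum_{i=1}^b\lambda_{lai}x_{lai}x_{lai}'\in B.\]

\begin{lemma}\label{lem:algebra}
Let $f_1,\ldots,f_r$ be multilinear polynomials of degree at most $2D$. Suppose that the degree $2D$ part $\bar f_j$ of $f_j$ satisfies
\[\bar f_j=\sum_{l=1}^rF_{jl}(\ell_{l1},\ldots,\ell_{lD})\quad\text{in }B,\]
where each $F_{jl}$ is a form of degree $D$. Suppose also that the polynomial
\[\Delta(y)=\det\big(F_{jl}(y_{l1},\ldots,y_{lD})\big)_{j,l\in[r]}\]
is nonzero. If the variables are independent fair bits, then
\[\mb{P}[f_1=\cdots=f_r=0]\le\big(D^2\sqrt{2/b}\big)^r.\]
\end{lemma}
\begin{proof}
Let $Z$ be the common zero set in the cube. Choose monomials which form a basis of the graded ring $B/(\bar f_1,\ldots,\bar f_r)$. Every monomial is a combination of chosen monomials, multiples of the $\bar f_j$, and multiples of squares of variables, all of the same degree. On $Z$, each $\bar f_j$ and each square agrees with a polynomial of smaller degree. By induction on the degree, the chosen monomials span all functions on $Z$. Therefore
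\begin{equation}\label{eq:hilbert}
|Z|\le\dim B/(\bar f_1,\ldots,\bar f_r).
\end{equation}

We next decompose $B$. It is the tensor product of the algebras $B_{la}$ generated by the variables with given $(l,a)$, each of dimension $4^b$. Multiplication by $\ell_{la}$ is nilpotent on $B_{la}$, and its number $J$ of Jordan blocks is the dimension of its cokernel. To compute $J$, rescale so that all $\lambda_{lai}=1$. Group the monomials according to the indices $i$ for which exactly one of $x_{lai},x_{lai}'$ occurs, and which one it is. If $j$ indices remain, then $\ell_{la}$ acts on the group as in Theorem~\ref{thm:up}. Using $\binom{j}{\lfloor j/2\rfloor}\le2^j/\sqrt{j+1}$ and Cauchy--Schwarz,
\begin{equation}\label{eq:blocks}
J=\sum_{j=0}^b\binom bj2^{b-j}\binom{j}{\lfloor j/2\rfloor}\le4^b\bigg(\sum_{j=0}^b\frac{2^{-b}}{j+1}\binom bj\bigg)^{1/2}\le4^b\sqrt{2/b}.
\end{equation}

Let $P=\mb{C}[y_{la}\colon l\in[r],a\in[D]]$ act on $B$, with $y_{la}$ acting as $\ell_{la}$. Then $B$ is a direct sum of $P$-modules $P/I_d$, where $I_d=(y_{la}^{d_{la}}\colon l\in[r],a\in[D])$. There is one summand for each choice of a Jordan block in every $B_{la}$, and the $d_{la}$ are the block sizes. Put $F_j=\sum_lF_{jl}(y_{l1},\ldots,y_{lD})$. The right side of \eqref{eq:hilbert} is the sum, over these choices, of $\dim P/(I_d+(F_1,\ldots,F_r))$.

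Fix one choice, and for each $l$ let $a_l$ be an index minimizing $d_{la}$. Since $\Delta$ is nonzero and homogeneous in each group of $D$ variables, there is a complex vector $u$ with all $u_{la_l}=1$ such that $\Delta((\zeta_{la}u_{la})_{l,a})\ne0$ for each of the finitely many $\zeta$ with all $\zeta_{la}^{d_{la}}=1$. By minimality of $d_{la_l}$, the forms
\[G_{la}=y_{la}^{d_{la}}-(u_{la}y_{la_l})^{d_{la}}\qquad(a\ne a_l)\]
belong to $I_d$. At a common zero of these forms, $y_{la}=\zeta_{la}u_{la}t_l$ for one such $\zeta$, where $t_l=y_{la_l}$. The equations $F_j=0$ then form an invertible linear system in $t_1^D,\ldots,t_r^D$, which forces $y=0$. Applying Theorem~\ref{thm:bezout} to the $rD$ forms $F_j$ and $G_{la}$ gives
\[\dim P/(I_d+(F_1,\ldots,F_r))\le\prod_{l=1}^r\Big(D\prod_{a\ne a_l}d_{la}\Big)\le\prod_{l=1}^r\Big(D\sum_{a'=1}^D\prod_{a\ne a'}d_{la}\Big).\]
Each $B_{la}$ has $J$ blocks, whose sizes sum to $4^b$. Summing over all choices gives $|Z|\le(D^2J4^{b(D-1)})^r$. Dividing by $4^{bDr}$ and using \eqref{eq:blocks} proves the lemma.
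\end{proof}

We now apply this to knots. A necklace has \emph{pattern} $C$ if its rings correspond, in order, to the endpoints of the chord diagram $C$, and two rings have nonzero linking number exactly when they are joined by a chord. If $C$ has $D$ chords and $e\in\mb{Z}_{\ge0}^D$, let $C^e$ be obtained by replacing the $a$th chord with $e_a$ parallel, nested copies. Write $C[b]=C^{(b,\ldots,b)}$.

\begin{proposition}\label{prop:point}
Let $D$ be sufficiently large and $r\le e^{\sqrt D}$. There are diagrams $C_1,\ldots,C_r$, each with $D$ chords, such that the following holds. If $S\subseteq[r]$ is nonempty, $\Gamma$ has pattern $\prod_{l\in S}C_l[b]$, and $x$ is uniformly random, then every knot type $K$ satisfies
\[\mb{P}[\Gamma(x)=K]\le\big(D^2\sqrt{2/b}\big)^{|S|}.\]
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:dasbach} and Gaussian elimination, there are diagrams $C_l$ and invariants $v_j$ of order at most $D$ whose symbols $w_j$ vanish on products and satisfy $w_j(C_l)=\mathbf{1}_{j=l}$. For $j\in S$ let $f_j(x)=v_j(\Gamma(x))-v_j(K)$.

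Let $x_{lai},x_{lai}'$ be the bits at the ends of the $i$th copy of the $a$th chord of $C_l$, and let $\lambda_{lai}$ be the linking number of their rings. By Lemma~\ref{lem:polynomial}, $f_j$ has degree at most $2D$. Its degree $2D$ part is a sum over sets of $D$ chords of the pattern. Each set contributes the value of $w_j$ on it, multiplied by the product of its terms $\lambda_{lai}x_{lai}x_{lai}'$.

A set which meets two of the factors $C_l[b]$ is a product and contributes $0$. In $B$, the $h$th elementary symmetric polynomial in the terms of $\ell_{la}$ equals $\ell_{la}^h/h!$. Thus $\bar f_j$ has the form required in Lemma~\ref{lem:algebra}, with
\[F_{jl}(y_1,\ldots,y_D)=\sum_{e_1+\cdots+e_D=D}w_j(C_l^e)\prod_{a=1}^D\frac{y_a^{e_a}}{e_a!}.\]
The coefficient of $\prod_{l,a}y_{la}$ in $\Delta$ is $\det(w_j(C_l))_{j,l\in S}=1$. So $\Delta\ne0$, and Lemma~\ref{lem:algebra} applies.
\end{proof}

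\section{Proof of Theorem~\ref{thm:main} and its consequence}\label{sec:main}
The following lemma, proved in the next section, supplies the required pattern.

\begin{lemma}\label{lem:pattern}
Let $\kappa\ge1$, let $r$ be sufficiently large in terms of $\kappa$, and let $E_1,\ldots,E_r$ be diagrams with $k\ge1$ chords each. Set
\[\delta=\frac{1}{8\kappa^3kr},\qquad L=\lceil60\kappa^2k\sqrt r\rceil.\]
Consider an $(m,\kappa,\delta)$-switchable knot with $m\ge2krL$. With probability at least $1-5^{-r}$, some subset of its rings has pattern $\prod_{l\in S}E_l$ for a set $S\subseteq[r]$ with $|S|\ge r/2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Lemma~\ref{lem:pattern}]
Take $\kappa$ from Lemma~\ref{lem:switchable}, and set
\[D=\lceil(\log n)^2\rceil,\qquad b=32D^4,\qquad k=Db,\qquad r=\bigg\lceil\frac{3n^{2/3}}{(\log n)^{14}}\bigg\rceil.\]
Then $r\le n\le e^{\sqrt D}$. Let $E_l=C_l[b]$, with $C_l$ from Proposition~\ref{prop:point}. With $\delta$ and $L$ as in Lemma~\ref{lem:pattern}, we have $\delta\le1/\kappa$ and
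\[2krL=O(k^2r^{3/2})=O(n/\log n).\]
Hence Lemmas~\ref{lem:switchable} and~\ref{lem:pattern} apply for large $n$.

Reveal $\mc{F}$ and $\Gamma$. If a subset of rings as in Lemma~\ref{lem:pattern} exists, choose the first one in a fixed ordering, and reveal the bits of all other rings. By \textbf{S1}, the remaining bits are independent and fair. Proposition~\ref{prop:point} bounds the conditional probability that $K_n=K$ by $4^{-r/2}$. Therefore
\[\mb{P}[K_n=K]\le5^{-r}+2^{-r}\le e^{-r/3}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crossing}]
The number of planar maps with at most $2h$ edges is $e^{O(h)}$, so there are $e^{O(h)}$ knot types with crossing number at most $h$. Take $h=n^{2/3}/(\log n)^{15}$ and sum the bound of Theorem~\ref{thm:main} over these types.
\end{proof}

\section{Finding linking patterns}\label{sec:pattern}
\begin{proof}[Proof of Lemma~\ref{lem:pattern}]
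Condition on $\mc{F}$. Call two rings \emph{linked} if their linking number is nonzero. Divide the first $2krL$ indices into consecutive intervals of length $L$, and assign these in order to the endpoints of $E_1\cdots E_r$.

We process the chords one at a time, first those of $E_1$, then those of $E_2$, and so on. For a chord with intervals $I$ and $I'$, reveal the rings in $I\cup I'$. Call $(i,j)\in I\times I'$ \emph{good} if $\gamma_i$ and $\gamma_j$ are linked and neither is linked to a previously selected ring. Select the first good pair if one exists; otherwise the chord \emph{fails}.

Condition on the history before a given chord. By \textbf{S2}, the rings in $I\cup I'$ are still independent with their original laws. At most $2kr$ rings have been selected, so \textbf{S3} shows that each pair is good with probability at least
\[\frac\delta\kappa-2(2kr\kappa\delta)(\kappa\delta)=\frac{\delta}{2\kappa}.\]
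Two distinct pairs sharing an index are both good with probability at most $\kappa^2\delta^2$, as one sees by conditioning on the shared ring. Disjoint pairs are independent. The number $Y$ of good pairs therefore satisfies
\[\mb{E}Y\ge\frac{L^2\delta}{2\kappa},\qquad\operatorname{Var}Y\le\mb{E}Y+2L^3\kappa^2\delta^2.\]
By Chebyshev's inequality,
\[\mb{P}[Y=0]\le\frac{2\kappa}{L^2\delta}+\frac{8\kappa^4}{L}\le\frac{16}{3600k}+\frac{8\kappa^2}{60k\sqrt r}\le\frac1{100k}.\]

Thus, given the history before $E_l$, some chord of $E_l$ fails with probability at most $1/100$. The probability that this happens for at least $r/2$ values of $l$ is at most $2^r100^{-r/2}=5^{-r}$. Otherwise, let $S$ be the set of $l$ with no failed chord. The rings selected for these $l$ have the required pattern.
\end{proof}

\section{Proof of Theorem~\ref{thm:limit}}\label{sec:limit}
We use three standard properties of petal diagrams (see \cite{CGHS19}).
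\begin{itemize}
\item The knot $\Pet(z_1,\ldots,z_n)$ depends only on the relative order of the heights.
\item It is unchanged by a cyclic shift of the sequence, which rotates the rose.
\item It is unchanged by deleting two consecutive entries when no other height lies between them, since the petal joining them can be pulled back through the axis.
\end{itemize}
By shifting the highest entry to the front, we see that $K_{2n+1}$ has the law of $\Pet(2,Z_1,\ldots,Z_n)$. Here the \emph{pairs} $Z_i$ are independent and uniform in $[0,1]^2$.

For pairs $\zeta_1,\ldots,\zeta_s\in(0,1)^2$ with distinct entries, define
\[g_s(\zeta_1,\ldots,\zeta_s)=\sum_{T\subseteq[s]}(-1)^{s-|T|}\,v\big(\Pet(2,(\zeta_i)_{i\in T})\big).\]
Each $g_s$ takes finitely many values. M\"obius inversion gives
\begin{equation}\label{eq:mobius}
v(\Pet(2,Z_1,\ldots,Z_n))=\sum_{s\ge0}\ \sum_{i_1<\cdots<i_s}g_s(Z_{i_1},\ldots,Z_{i_s}).
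\end{equation}

\begin{lemma}\label{lem:cancel}
If $0\le t\le s$ and $s+t>2D$, then the average of $g_s$ over any $t$ of its arguments is $0$. If $v$ has order exactly $D$, then $g_{2D}$ is nonzero on a set of positive measure.
\end{lemma}
\begin{proof}
Deleting a pair $(y,z)$ has the same effect as replacing $z$ by a height $y'$ very close to $y$. Thus $g_s$ is the top coefficient of $v(\Gamma(x))$ for a necklace with $s$ rings, one for each pair. Lemma~\ref{lem:polynomial} gives $g_s=0$ for $s>2D$, and shows that $g_{2D}$ equals \eqref{eq:leading}.

If $v$ has order exactly $D$, choose a matching $M$ on which its symbol is nonzero. On an open set of arguments, the intervals spanned by $\zeta_i$ and $\zeta_j$ interleave for $\{i,j\}\in M$ and are disjoint otherwise. By \eqref{eq:kernel}, only $M$ contributes there, so $g_{2D}\ne0$ on this set.

Now let $y',z'$ be very close to $y,z$. The four consecutive entries $y,z,z',y'$ can be deleted in two steps. Expanding the definition of $g_{s+1}$ therefore gives
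\[g_{s+1}(\ldots,(y,z),(z',y'),\ldots)=-g_s(\ldots,(y,z),\ldots)-g_s(\ldots,(z,y),\ldots).\]
Apply this at $t$ arguments. The sum of $g_s$ over the $2^t$ ways of reversing those pairs is then, up to sign, a value of $g_{s+t}$. This is $0$ when $s+t>2D$. Reversing a pair preserves its law, so the average vanishes.
\end{proof}

The rest is the usual limit argument for $U$-statistics (compare \cite[Chapter~11]{Jan97}).

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\mb{E}_j$ denote averaging over the $j$th argument. For $A\subseteq[s]$, put $u=|A|$, $t=s-u$, and
\[g_{s,A}=\prod_{j\in A}(1-\mb{E}_j)\prod_{j\notin A}\mb{E}_j\,g_s.\]
Then $g_s=\sum_Ag_{s,A}$. The function $g_{s,A}$ depends on $u$ arguments and has mean zero in each. By Lemma~\ref{lem:cancel}, it vanishes unless $s+t\le2D$.

The contribution of $g_{s,A}$ to \eqref{eq:mobius} is
\[\Sigma_{s,A}=\sum_{i_1<\cdots<i_u}N(i_1,\ldots,i_u)\,g_{s,A}(Z_{i_1},\ldots,Z_{i_u}),\]
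where $N$ counts the ways to insert the other $t$ indices. Suppose that $h_0,\ldots,h_u$ elements of $[s]\setminus A$ lie in the successive gaps of $A$. With $\tau_0=0$ and $\tau_{u+1}=1$, we have uniformly
\[n^{-t}N(i)=Q_{s,A}(i/n)+O(1/n),\qquad Q_{s,A}(\tau)=\prod_{j=0}^u\frac{(\tau_{j+1}-\tau_j)^{h_j}}{h_j!}.\]
Let $W$ be white noise on $[0,1]\times[0,1]^2$. We claim that, jointly in $s$ and $A$,
\begin{equation}\label{eq:wiener}
\frac{\Sigma_{s,A}}{n^{t+u/2}}\overset{d.}{\longrightarrow}\int_{\tau_1<\cdots<\tau_u}Q_{s,A}(\tau)\,g_{s,A}(\zeta)\,W(d\tau_1,d\zeta_1)\cdots W(d\tau_u,d\zeta_u).
\end{equation}
For $u=0$ the right side is read as a constant, and the claim is immediate.

For $u\ge1$, the terms of $\Sigma_{s,A}$ are orthogonal, so the error $O(1/n)$ is negligible in $L^2$. Approximate $Q_{s,A}$ in $L^2$ of the simplex by a step function on products of disjoint intervals. Approximate $g_{s,A}$ in $L^2$ by a finite sum of products of mean zero functions of one pair. By orthogonality and convergence of Riemann sums, the resulting $L^2$ errors on both sides of \eqref{eq:wiener} can be made arbitrarily small for large $n$.

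After these replacements, the left side is a fixed polynomial in finitely many sums $n^{-1/2}\sum_{i/n\in I}\phi(Z_i)$, where $I$ is an interval and $\mb{E}\phi(Z_1)=0$. The right side is the same polynomial in the Gaussians $W(\mathbf{1}_I\otimes\phi)$. The multivariate central limit theorem now gives \eqref{eq:wiener}. The argument applies simultaneously to any finite set of invariants.

Since $t+u/2=(s+t)/2$, division by $n^D$ removes all terms except those with $s+t=2D$. We define $H_v$ to be the sum of the corresponding integrals, whose orders $u=2D-2t$ are even.

Finally, Lemma~\ref{lem:cancel} with $t=1$ gives $g_{2D,[2D]}=g_{2D}$. If $v$ has order exactly $D$, this kernel is nonzero, so $H_v$ has a nonzero component of order $2D$. Theorem~\ref{thm:density} then shows that $H_v$ has a density.
\end{proof}

\end{document}
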